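\documentclass[12pt]{amsart}
\usepackage{amssymb,amsfonts,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ot}{\otimes}
\renewcommand{\k}{\Bbbk}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cC}{\mathcal{C}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\rk}{rk}

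\begin{document}

\title{Murphy's law for deformations of quantum symmetric algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the graded deformations of quantum symmetric algebras contain the
moduli problems of projective geometry. Every Hilbert scheme of subschemes of
codimension at least three is, up to smooth morphisms, an open subscheme of the
moduli space of quantum polynomial rings. Hence every singularity of finite
type over the integers occurs on this moduli space. In particular there are
quantum polynomial rings in every positive characteristic that do not lift to
characteristic zero, and there are components that are nowhere reduced or not
unirational. The same singularities occur for group extensions, for
noncommutative projective spaces, and, in characteristic zero, for quadratic
Poisson structures.
\end{abstract}

\maketitle

\section{Introduction}

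A quantum symmetric algebra is a polynomial ring whose variables commute up to
nonzero scalars. Naidu, Shroff, and Witherspoon \cite{NSW} determined the
Hochschild cohomology of these algebras, and of their extensions by diagonal
actions of finite groups, as a step toward finding their deformations.
Deformations that add group elements to the commutation relations became the
quantum Drinfeld Hecke algebras of \cite{LS,NW}. Deformations that keep the
relations quadratic lead to an older problem, the classification of
{\em quantum polynomial rings}. These are the noetherian Koszul Artin--Schelter
regular domains with the Hilbert series of a polynomial ring, and they serve as
homogeneous coordinate rings of noncommutative projective spaces.

The known answers are orderly. In three variables the classification is due to
Artin, Schelter, Tate, and Van den Bergh \cite{AS,ATV}. In four variables, Pym
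\cite{P} showed that the Calabi--Yau deformations of the commutative ring form
six families; see \cite{BI} for recent work on other families. In any number of
variables, Kontsevich \cite{K} identified the formal deformations of the
commutative ring with quadratic Poisson structures. The work closest to this
paper is that of Matviichuk, Pym, and Schedler \cite{MPS}. For Calabi--Yau
quantum symmetric algebras satisfying an explicit genericity condition, they
prove that the first order deformations of nonzero torus weight are jointly
unobstructed, and they obtain many components of the moduli space in this way.
This leaves the question of what the obstructions and the components can be in
general. In this paper we show that they can be as complicated as those of any
Hilbert scheme.

To be precise, let $V$ be free on $x_1,\ldots,x_N$, and write
$$
S_{\bf q}(V)=\k\langle x_1,\ldots,x_N\rangle/(x_ix_j-q_{i,j}x_jx_i),
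\qquad q_{i,i}=q_{i,j}q_{j,i}=1,
$$
for a quantum symmetric algebra over a field $\k$. Let $\cM_N$ be the scheme
over $\Z$ that parametrizes quadratic algebras on $V$ whose components of
degrees two and three have the same ranks as for the polynomial ring. At a
Koszul algebra, $\cM_N$ is a versal space for graded deformations
(Lemma~\ref{flat}). Our main result is the following.

\medskip

\noindent{\bf Theorem \ref{main}.} {\em Let $\cH$ be the Hilbert scheme over
$\Z$ of subschemes of $\PP^{r-1}$ with a fixed nonzero Hilbert polynomial, of
codimension at least three. For some $N$ there are smooth morphisms of finite
type
$$
\cH\longleftarrow\cY\longrightarrow\cM_N,
$$
the first of which is surjective. Each algebra in the image of the second is a
quantum polynomial ring that degenerates to a quantum symmetric algebra. If two
geometric points of $\cY$ give isomorphic graded algebras, then the
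corresponding subschemes are projectively equivalent.}

\medskip

Following Vakil \cite{V}, a {\em singularity type} is a class of pointed schemes
of finite type over $\Z$ under the equivalence relation generated by smooth
morphisms. A moduli space satisfies {\em Murphy's law} if every singularity type
occurs on it. Vakil proved this for Hilbert schemes, and so we obtain:

\medskip

\noindent{\bf Corollary \ref{murphy}.} {\em Every singularity type occurs on
some $\cM_N$, at a quantum polynomial ring that degenerates to a quantum
symmetric algebra.}

\medskip

Corollary \ref{pathologies} lists some consequences. For each prime $p$ there is
a quantum polynomial ring over a finite field of characteristic $p$ that does
not lift modulo $p^2$. Over $\CC$ there are components of the moduli space that
are nowhere reduced, and components that dominate the moduli space of curves of
any given genus. The same singularities occur in the deformation spaces of skew
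group algebras and of noncommutative projective spaces
(Theorem~\ref{variants}), and in characteristic zero on the scheme of quadratic
Poisson structures (Corollary~\ref{poisson}).

It is easy to write down quantum polynomial rings whose relations encode a
complex of free modules over a polynomial ring. The difficulty is to arrange
that they have no deformations other than the intended ones. We do this in two
stages. First we twist the multiplication by a generic bicharacter, as in
\cite{AST}. The computation in \cite{NSW} then shows that every deformation
retains a large grading. Second, we adjoin pairs of variables with
$uv-pvu=Q$, a construction studied by Jordan \cite{Jo}. When $p\neq1$, such a
pair forces $Q$ to remain normal in every deformation, and enough of these
conditions determine all the relations. The plan of comparing one moduli space
with another through smooth morphisms is Vakil's. Torus weights are used to
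confine deformations in \cite{MPS}, and in Jelisiejew's work on the Hilbert
scheme of points \cite{Je}.

The number $N$ that we obtain is large, and we prove nothing about small $N$.
The prescribed singularities lie in every neighborhood of $S_{\bf q}(V)$; we do
not claim that they occur at the point $S_{\bf q}(V)$ itself.

\medskip

\noindent{\bf Organization.} Section~\ref{prelim} collects facts on flatness and
Hochschild cohomology. In Section~\ref{construction} we attach a quantum
polynomial ring to a linear complex, and in Section~\ref{deformations} we find
all of its deformations. Section~\ref{hilbert} applies this to resolutions of
ideals and contains the proofs of the results above.

\section{Preliminaries}\label{prelim}

The field $\k$ has arbitrary characteristic. Let $(R,\m)$ be a commutative local
ring with residue field $\k$; mixed characteristic is allowed. A
{\em deformation} over $R$ of a graded $\k$-algebra is a graded $R$-algebra,
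with free components of finite rank, whose reduction is identified with the
given algebra.

A family of algebras over a scheme $\cZ$ is {\em versal} at $\zeta\in\cZ(\k)$ if
the following holds for every surjection $R'\to R$ of Artin local rings with
residue field $\k$ and every $\zeta_R\in\cZ(R)$ over $\zeta$: each deformation
over $R'$ that lifts the member at $\zeta_R$ is isomorphic, by a map reducing to
the identity over $R$, to the member at some lift of $\zeta_R$ to $R'$. It is
enough to check this for {\em small} surjections, those whose kernel is killed
by the maximal ideal.

\subsection{The moduli space}

An $R$-point of $\cM_N$ is a direct summand $\rho\subset V_R\ot V_R$ of rank
$\binom N2$ such that the degree three component of $T(V_R)/(\rho)$ is locally
free of rank $\binom{N+2}{3}$. This defines a locally closed subscheme of a
Grassmannian, on which $\GL_N$ acts.

\begin{lemma}\label{split}
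Let $M'\xrightarrow{a}M\xrightarrow{b}M''$ be a complex of free modules of
finite rank over a local ring that is exact modulo $\m$. Then it is exact, and
the images of $a$ and $b$ are direct summands. Hence the kernels and cokernels
are free and commute with base change, and the complex stays exact after
tensoring with any module.
\end{lemma}

\begin{proof}
Write $M=M_1\oplus M_2$, where $M_1\subset a(M')$ lifts the image of $a$ modulo
$\m$. Then $b(M_1)=0$. The restriction of $b$ to $M_2$ is injective modulo $\m$,
hence split injective. Thus $\ker b=M_1=a(M')$.
\end{proof}

The next lemma is Drinfeld's Koszul deformation principle \cite{D}. We include a
proof because we need it in mixed characteristic.

\begin{lemma}\label{flat}
Let $\rho\in\cM_N(R)$ with $R$ local, and let $A=T(V_R)/(\rho)$. If $A/\m A$ is
Koszul, then $A$ is a deformation of $A/\m A$. Every deformation of $A/\m A$
over $R$ is isomorphic to one of this form.
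\end{lemma}

\begin{proof}
Since $A_3$ is free, $K=(\rho\ot V)\cap(V\ot\rho)$ is free and commutes with
base change. For $d\geq4$, the last map in the complex
$$
A_{d-3}\ot K\longrightarrow A_{d-2}\ot\rho\longrightarrow A_{d-1}\ot V
$$
has cokernel $A_d$. The terms are free by induction, and the complex is exact
modulo $\m$ by Koszulity. So $A_d$ is free by Lemma~\ref{split}. Conversely, a
deformation of a quadratic algebra is quadratic by Nakayama's lemma.
\end{proof}

\subsection{Hochschild cohomology}

Let $A$ be a Koszul algebra over $\k$ with quadratic dual $A^!$. For a graded
automorphism $g$, let $A_g$ be the bimodule $A$ with its right action twisted by
$g$. We write $\HH^m(A,A_g)_0$ for the part of Hochschild cohomology given by
degree preserving cochains. It is the cohomology of the Koszul cochain complex
\begin{equation}\label{koszul}
A_0\ot A^!_0\longrightarrow A_1\ot A^!_1\longrightarrow A_2\ot A^!_2
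\longrightarrow\cdots,
\end{equation}
whose differential is the difference, with the usual signs, of left
multiplication by $\sum x_i\ot x_i^*$ and right multiplication by
$\sum g(x_i)\ot x_i^*$; see \cite{VdB1}.

For $A=S_{\bf q}(V)$ and $g(x_i)=\lambda_ix_i$, this complex is graded by
$\Z^N$. The monomial $x^\alpha\ot(x^*)^{\wedge\alpha'}$, where
$\alpha'\in\{0,1\}^N$, has multidegree $\gamma=\alpha-\alpha'$.

\begin{lemma}[{\cite[Section 4.1]{NSW}}]\label{NSW}
If $\prod_kq_{i,k}^{\gamma_k}\neq\lambda_i$ for some $i$ with $\gamma_i\geq0$,
then the part of \eqref{koszul} of multidegree $\gamma$ is exact.
\end{lemma}

The proof in \cite{NSW} is written for characteristic zero and for $g$ of finite
order. Its contracting homotopy is an average over all indices $i$ as in the
lemma. The summand for a single such index is already a contracting homotopy, so
neither restriction is needed. (The case $g=1$ is proved this way in
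\cite{MPS}.)

We also deform {\em $\Z$-algebras}, that is, linear categories with set of
objects $\Z$. For these, cochains and deformations are required to respect the
objects. A graded algebra $A$ gives a $\Z$-algebra $\check A$ with
$\check A_{i,j}=A_{j-i}$. When $A$ is a quantum polynomial ring, $\check A$ is
the associated noncommutative projective space in the sense of \cite{BP,VdB2}.

\begin{lemma}\label{lift}
Let $\Lambda$ be a graded algebra or a $\Z$-algebra over $\k$ with finite
dimensional components. Suppose that $\Lambda$ has a further grading by an
abelian group $\Gamma$, and that $\HH^2(\Lambda)_0$ vanishes in each nonzero
$\Gamma$-degree. Let $R'\to R$ be small and let $\Lambda'$ be a deformation over
$R'$. Then any $\Gamma$-grading of $\Lambda'\ot R$ that lifts the grading of
$\Lambda$ lifts to $\Lambda'$.
\end{lemma}

\begin{proof}
Let $I$ be the kernel of $R'\to R$. Lift the grading to a decomposition of
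$\Lambda'$ into free modules, and write the product as $\sum_\ell\mu_\ell$, with
$\mu_\ell$ of degree $\ell\in\Gamma$. For $\ell\neq0$, the map $\mu_\ell$ takes
values in $I\Lambda'=I\ot_\k\Lambda$, and the degree $\ell$ part of the
associative law says that it is a Hochschild cocycle. So it is the coboundary of
a cochain $\eta_\ell$ of degree $\ell$. The sum $\eta=\sum\eta_\ell$ is finite on
each component, and $1+\eta$ or $1-\eta$ carries the decomposition to a grading.
\end{proof}

\section{The quantum polynomial ring of a linear complex}\label{construction}

Fix free modules $W,E,U$ of rank at least three, and a free module $F$ with
basis $(f_j)_{j\in J_F}$. Put $P=S(W)$. Let $\cC$ be the scheme over $\Z$ of
pairs of linear maps $\phi:F\to W\ot U$ and $\psi:U\to W\ot E$ such that
\begin{equation}\label{complex}
P\ot F\xrightarrow{\ \phi\ }P\ot U\xrightarrow{\ \psi\ }P\ot E
\end{equation}
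is a complex and the following open conditions hold:
\begin{enumerate}
\item[(C1)] the maps $F\to W\ot U$ and $U\to W\ot E$ are split injective;
\item[(C2)] the map $W^*\ot F\to U$ induced by $\phi$ is surjective.
\end{enumerate}

\subsection{Generators and relations}

A {\em frame} of a free module of rank $n$ is a list of $n+2$ vectors, any $n$
of which form a basis. An automorphism that has $n+1$ of them as eigenvectors is
a scalar. Choose frames $(a_j)_{j\in J_W}$ of $W$ and $(a_j)_{j\in J_E}$ of $E$,
and put $J=J_W\sqcup J_E\sqcup J_F$. For $j\in J$ choose a scalar $p_j$ such
that $p_j$ and $p_j-1$ are units. Let
$$
V=W\oplus E\oplus U\oplus\langle s,t,z\rangle\oplus
\bigoplus_{j\in J}\langle u_j,v_j\rangle,\qquad N=\rk V.
$$
We call $W$, $E$, $U$, and the lines spanned by the other variables the
{\em blocks} of $V$. Put
$$
Q_j=a_js\quad(j\in J_W\sqcup J_E),\qquad Q_j=\phi(f_j)\in WU\quad(j\in J_F).
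$$
Define $A^\circ$ to be the algebra generated by $V$ in which all variables
commute, except that
\begin{equation}\label{relations}
zm-mz=\psi(m)\in WE\quad(m\in U),\qquad u_jv_j-p_jv_ju_j=Q_j\quad(j\in J).
\end{equation}

The variables of $W,E,U,s,t,z$, subject to their relations, define an Ore
extension $B^\circ$ of a commutative polynomial ring by the derivation $\psi$.
Each $Q_j$ is central in $B^\circ$; for $j\in J_F$ this is the equation
$\psi\phi=0$. We may therefore adjoin $u_j$ and then $v_j$ by Ore extensions,
one $j$ at a time. So $A^\circ$ is an iterated Ore extension.

\begin{example}
Let $W,E,U$ have bases $y_i,e_i,m_i$, with $i\in\Z/3$, and let \eqref{complex}
be part of the Koszul complex. Then
$$
zm_i-m_iz=y_{i+1}e_{i+2}-y_{i+2}e_{i+1},
$$
and $J_F$ has one element, for which $Q_j=y_1m_1+y_2m_2+y_3m_3$. Here $|J|=11$
and $N=34$.
\end{example}

\subsection{Weights and twisting}

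Let $L$ be the free abelian group on the {\em basic weights}
$[W],[E],[U],[s],[t]$, and $[u_j]$ for $j\in J$. Give each block the weight
named after it, and put
$$
[z]=[W]+[E]-[U],\qquad [v_j]=[Q_j]-[u_j].
$$
Here $[Q_j]$ is one of $[W]+[s]$, $[E]+[s]$, $[W]+[U]$. Then $A^\circ$ is
$L$-graded, so the torus $T=\Hom(L,\mathbb G_m)$ acts on it. This torus contains
the scalar automorphisms, and its weight spaces in $V$ are the blocks.

\begin{lemma}\label{sums}
An unordered pair of blocks is determined by the sum of its weights, except that
$[W]+[E]=[U]+[z]$, and that $[u_j]+[v_j]=[Q_j]$ for each $j$.
\end{lemma}

\begin{proof}
Unless the pair is some $\{u_j,v_j\}$, the coefficients of the $[u_j]$ in the
sum show which of the variables $u_j,v_j$ occur in it. The weights of
$W,E,U,s,t,z$ satisfy only the relation defining $[z]$.
\end{proof}

Order the basic weights as $\ell_1,\ell_2,\ldots$, and consider bicharacters
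$\kappa$ of $L$ with $\kappa(\ell_i,\ell_k)=1$ for $i\geq k$. They form a torus,
which is identified with the torus of alternating bicharacters by
$\beta(\ell,\ell')=\kappa(\ell,\ell')/\kappa(\ell',\ell)$. The {\em twist} of an
$L$-graded algebra by $\kappa$ has the product $a*b=\kappa([a],[b])\,ab$, where
$[a]$ is the weight of $a$.

Let $D$ be the finite set of nonzero weights $[x_a]+[x_b]-[x_c]-[x_d]$, where
$x_1,\ldots,x_N$ are the variables of $V$. We call $\kappa$ {\em generic} if,
for each $\ell\in D$, the three scalars
\begin{equation}\label{triple}
\beta([W],\ell),\qquad\beta([E],\ell),\qquad\beta([U],\ell)
\end{equation}
are not all equal. This is an open condition. It is nonempty in every
characteristic, because $\ell$ is not proportional to both $[W]-[E]$ and
$[W]-[U]$.

Let $\cZ$ be the scheme of all data
$\zeta=(\phi,\psi,(a_j),(p_j),\kappa)$ with $\kappa$ generic, and let
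$A(\zeta)$ be the twist of $A^\circ$ by $\kappa$. The projection $\cZ\to\cC$ is
smooth and surjective, with geometrically irreducible fibers.

Over a field, $A(\zeta)$ is again a graded iterated Ore extension, and its
relations form a quadratic Gr\"obner basis. Hence it is a quantum polynomial
ring. Multiplying the right sides of \eqref{relations} by a parameter $\tau$
gives a flat family $A(\zeta)_\tau$. For $\tau\neq0$, rescaling $z$ and the
$v_j$ shows that $A(\zeta)_\tau\cong A(\zeta)$ as $L$-graded algebras. At
$\tau=0$ we get $S_{\bf q}(V)$, where
\begin{equation}\label{q}
q_{i,k}=\beta([x_i],[x_k])\quad
\text{unless $\{x_i,x_k\}=\{u_j,v_j\}$ for some $j$},
\end{equation}
and in the excluded case there is an extra factor $p_j^{\pm1}$. This is the
sense in which $A(\zeta)$ {\em degenerates} to a quantum symmetric algebra. In
particular, the ordered monomials form a basis of $A(\zeta)$ for every order on
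the variables.

\section{The deformations of $A(\zeta)$}\label{deformations}

\begin{theorem}\label{versal}
The family $A(\zeta)$ is versal at every point of $\cZ$. Hence the morphism
$\GL_N\times\cZ\to\cM_N$ is smooth.
\end{theorem}

We first exclude deformations that break the $L$-grading, and then classify
those that preserve it.

\subsection{Nonzero weights}

\begin{lemma}\label{vanish}
Let $A=A(\zeta)$ with $\zeta\in\cZ(\k)$, let $g\in T(\k)$, and let $\ell\in L$.
The weight $\ell$ part of $\HH^2(A,A_g)_0$ is zero if $\ell\notin D\cup\{0\}$,
or if $\beta([Y],\ell)\neq g([Y])$ for some $Y\in\{W,E,U\}$. In particular, if
$g$ is a scalar automorphism, then $\HH^2(A,A_g)_0$ is concentrated in weight
zero.
\end{lemma}

\begin{proof}
The weights of $A_2\ot A_2^!$ lie in $D\cup\{0\}$, which settles the first case.
For the second, note that the algebras $A_\tau=A(\zeta)_\tau$ are Koszul with the
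same $L$-graded Hilbert series. So the weight $\ell$ parts of their complexes
\eqref{koszul} form a complex of vector bundles on the $\tau$-line. By
semicontinuity it suffices to treat $\tau=0$.

A multidegree $\gamma$ of $A_2\ot A_2^!$ has at most two negative entries. Since
$Y$ has rank at least three, some variable $x_i\in Y$ has $\gamma_i\geq0$. If
$\gamma$ has weight $\ell$, then \eqref{q} gives
$\prod_kq_{i,k}^{\gamma_k}=\beta([Y],\ell)\neq g([Y])$, and Lemma~\ref{NSW}
applies. The last statement follows because $\kappa$ is generic.
\end{proof}

\subsection{Weight zero}

\begin{proposition}\label{graded}
Let $R$ be an Artin local ring with residue field $\k$, and let
$\bar\zeta\in\cZ(\k)$. Let $A$ be an $L$-graded deformation of $A(\bar\zeta)$
over $R$, with $A_1$ identified with $V_R$ as an $L$-graded module. Then
$A=A(\zeta)$ for a unique $\zeta\in\cZ(R)$ lifting $\bar\zeta$.
\end{proposition}

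\begin{proof}
Uniqueness holds because $\kappa$ can be read from the commutation of the blocks
of basic weight, and the other data from the remaining relations. For existence,
we twist by the inverse of a lift of $\bar\kappa$, and so assume that
$A/\m A=A^\circ$. We must show that a further twist, trivial modulo $\m$, has
the relations of Section~\ref{construction}.

We use two facts throughout. The ordered monomials form an $R$-basis of $A$, for
any order of the variables. A homogeneous element that is nonzero modulo $\m$ is
not a zero divisor. Let $B$ be the subalgebra generated by $W,E,U,s,t,z$, and let
$A^{(j)}$ be the subalgebra generated by all variables other than $u_j,v_j$.

\smallskip

{\em Step 1: Conjugation by $u_j$ and $v_j$.} Let $x\in\{u_j,v_j\}$, and let $Y$
be a block other than these two. By Lemma~\ref{sums}, both $xY$ and $Yx$ equal
the weight $[x]+[Y]$ part of $A_2$. So there is an $L$-graded automorphism
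$\sigma_x$ of $A^{(j)}$ with
$$
xa=\sigma_x(a)\,x\qquad(a\in A^{(j)}).
$$
It is congruent to the identity on each block, so
$\sigma_x(a)-a\in\m A^{(j)}$. It preserves $B$.

\smallskip

{\em Step 2: The subalgebra $B$.} Fix $j$, and order the variables so that $u_j$
and $v_j$ come last. Let $\mathfrak a\subset R$ be the ideal of all coefficients
of $u_jv_j$ in elements of $A^{(j)}_2$. We claim that $\mathfrak a=0$. The other
ordered monomials of weight $[Q_j]$ lie in $A^{(j)}$, so $c\,u_jv_j\in A^{(j)}$
for every $c\in\mathfrak a$. By Step 1,
$$
c\,u_j^2v_j=c\,u_jv_ju_j+n\,u_j
$$
for some $n\in\m A^{(j)}_2$ of weight $[Q_j]$. The coefficient of $u_j^2v_j$ in
$u_jv_ju_j$ reduces to $\bar p_j^{\,-1}$ modulo $\m$, and its coefficient in
$nu_j$ lies in $\m\mathfrak a$. As $\bar p_j\neq1$, we get $c\in\m\mathfrak a$.
Thus $\mathfrak a=0$.

It follows that each product of two generators of $B$ is a combination of
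ordered monomials in these generators. The quadratic algebra with these
relations reduces to $B^\circ$, so it is spanned by ordered monomials by
Nakayama's lemma. Hence $B$ is a deformation of $B^\circ$, and $A$ is a free
left $B$-module on the ordered monomials in the $u_j$ and $v_j$.

Since $v_ju_j\in A^{(i)}$ for all $i\neq j$, we also have
$v_ju_j\in R\,u_jv_j+B_2$. So there is a unique lift $p_j$ of $\bar p_j$ such
that
$$
Q_j:=u_jv_j-p_jv_ju_j
$$
lies in $B$. By Lemma~\ref{sums}, $Q_j=a_js$ for $j\in J_W\sqcup J_E$, where the
$a_j$ form frames of $W$ and $E$. For $j\in J_F$ we have $Q_j\in WU$, and we
define $\phi$ by $\phi(f_j)=Q_j$.

\smallskip

{\em Step 3: The elements $Q_j$ are normal in $B$.} For $b\in B$,
$$
Q_jb=\sigma_{u_j}\sigma_{v_j}(b)\,u_jv_j
-\sigma_{v_j}\sigma_{u_j}(b)\,(u_jv_j-Q_j).
$$
Taking components in $B$ gives
\begin{equation}\label{normal}
Q_jb=\tau_j(b)\,Q_j,\qquad\tau_j:=\sigma_{v_j}\sigma_{u_j}.
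\end{equation}
By Lemma~\ref{sums} applied inside $B$, together with Step 1, the elements $s$
and $t$ are normal in $A$. We define $\sigma_s$ and $\sigma_t$ by the same rule
as in Step 1.

\smallskip

{\em Step 4: The blocks $W$ and $E$.} Let $\sigma$ be one of
$\sigma_s,\sigma_t,\sigma_{u_i},\sigma_{v_i}$. For all $j$ with at most one
exception, $\sigma$ is defined on $u_j$ and $v_j$ and rescales them, so $Q_j$ is
an eigenvector of $\sigma$. Since $\sigma$ also rescales $s$, all but at most
one of the frame vectors are eigenvectors. Hence $\sigma$ is a scalar on $W$ and
on $E$.

For $j\in J_W$, equation \eqref{normal} gives $a_jb=\theta_j(b)\,a_j$ for all
$b\in B$, where $\theta_j=\tau_j\sigma_s^{-1}$. This automorphism is a scalar on
$W$ and fixes $a_j$. So the elements of $W$ commute with one another. Now write
one frame vector as $a_k=\sum c_ia_i$, in terms of $\rk W$ others. The $c_i$ are
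units. If $b$ lies in a block $Y\neq W$ of $B$, then
$$
\sum c_i\,\theta_k(b)\,a_i=a_kb=\sum c_i\,\theta_i(b)\,a_i .
$$
The multiplication $Y\ot W\to B_2$ is injective, so $\theta_i(b)=\theta_k(b)$.
Thus there is one automorphism $\theta_W$ of $B$, scalar on $W$ and $E$, with
$yb=\theta_W(b)\,y$ for all $y\in W$ and $b\in B$. In the same way the elements
of $E$ commute with one another, and we obtain $\theta_E$.

\smallskip

{\em Step 5: The block $U$.} The weight $[W]+[E]$ part of $B_2$ is
$Uz\oplus WE$, so
\begin{equation}\label{z}
zm=\lambda(m)\,z+\psi(m)\qquad(m\in U)
\end{equation}
for some $\lambda\in\GL(U)$ and some split injection $\psi:U\to W\ot E$. Suppose
that an $L$-graded automorphism $\sigma$ of $B$ acts on $W,E,z$ by scalars
$c_W,c_E,c_z$. Apply $\sigma$ to \eqref{z} and compare components in $WE$. This
gives $c_z\psi(\sigma m)=c_Wc_E\psi(m)$. Therefore $\sigma$ acts on $U$ by a
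scalar $c_U$, and
\begin{equation}\label{scalars}
c_Uc_z=c_Wc_E .
\end{equation}
This applies to all the automorphisms considered in Step 4.

\smallskip

{\em Step 6: A twist.} By Steps 4 and 5, any two distinct blocks of basic weight
commute up to a scalar in $1+\m$. After a twist that is trivial modulo $\m$, they
commute. Steps 1--5 apply to the twisted algebra, and we keep their notation.
Now $\theta_W,\theta_E,\sigma_s,\sigma_t$, and the $\sigma_{u_j}$ are trivial on
$W,E,U,s,t$. By \eqref{scalars} they also fix $z$. So $W,E,s,t$ are central in
$B$, and each $u_j$ commutes with $B$.

Next consider $\tau_j$, which equals $\sigma_{v_j}$ on $B$. By \eqref{normal} it
fixes every element of $B$ that commutes with $Q_j$. For $j\in J_W\sqcup J_E$,
that is all of $B$. For $j\in J_F$, it fixes $W,E,s,t$, and $Q_j\in WU$. Being a
scalar on $U$, it fixes $U$, and then $z$ by \eqref{scalars}. In every case
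$Q_j$ is central in $B$ and $v_j$ commutes with $B$.

\smallskip

{\em Step 7: The complex.} For $j\in J_F$ write $Q_j=\sum_ky_km_{j,k}$, where
$(y_k)$ is a basis of $W$. The elements $m_{j,k}$ span $U$, by (C2) and
Nakayama's lemma. For $m\in U$ we have
$$
0=Q_jm-mQ_j=\sum_ky_k\,(m_{j,k}m-m\,m_{j,k}).
$$
Each commutator has weight $2[U]$, so it is a combination of ordered monomials
in $U$. Hence each commutator vanishes, and the elements of $U$ commute with one
another. Similarly,
$$
0=zQ_j-Q_jz=\sum_ky_k\bigl(\lambda(m_{j,k})-m_{j,k}\bigr)z
+\sum_ky_k\,\psi(m_{j,k}).
$$
The two sums involve disjoint sets of ordered monomials. The vanishing of the
first gives $\lambda=1$, and the vanishing of the second gives $\psi\phi=0$.
Thus $(\phi,\psi)\in\cC(R)$.

\smallskip

{\em Step 8: The remaining commutators.} Let $i\neq j$. The automorphism
$\sigma_{u_i}$ fixes $u_j$ and $Q_j$, so it fixes $v_j$. By symmetry $v_i$
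commutes with $u_j$. Thus $\sigma_{v_i}$ also fixes $u_j$ and $Q_j$, and so it
fixes $v_j$.

All the relations of Section~\ref{construction} now hold in $A$. Comparing ranks
shows that they define $A$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{versal}]
Let $R'\to R$ be small, and let $A'$ be a deformation over $R'$ lifting
$A(\zeta_R)$. By Lemma~\ref{vanish} with $g=1$ and Lemma~\ref{lift}, the
$L$-grading lifts to $A'$. Lift the variables to homogeneous elements of $A'_1$.
By Proposition~\ref{graded}, $A'=A(\zeta')$ for some $\zeta'\in\cZ(R')$, and the
uniqueness statement shows that $\zeta'$ lifts $\zeta_R$. This proves versality.
By Lemma~\ref{flat}, versality is the infinitesimal criterion for smoothness of
$\GL_N\times\cZ\to\cM_N$.
\end{proof}

\subsection{Group extensions and noncommutative projective spaces}

Let $G\subset T(\k)$ be a finite group, of order invertible in $\k$, that acts
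faithfully on $W\oplus E\oplus U$. It lifts uniquely to $T(R)$ for each Artin
local ring $R$. We call $\kappa$ {\em generic for $G$} if no triple
\eqref{triple} with $\ell\in D$ is proportional to
$(g([W]),g([E]),g([U]))$ for any $g\in G$. This is again a nonempty open
condition.

\begin{theorem}\label{variants}
Let $\zeta\in\cZ(\k)$.
\begin{enumerate}
\item If $\kappa$ is generic for $G$, then the family of skew group algebras
$A(\zeta)\rtimes G$ is versal at $\zeta$.
\item The family of $\Z$-algebras $\check A(\zeta)$ is versal at $\zeta$.
\end{enumerate}
\end{theorem}

\begin{proof}
Put $A=A(\zeta)$. Let $R'\to R$ be small, and let $\Lambda'$ be a deformation
over $R'$ lifting the member at $\zeta_R$.

(1) The algebra $A\rtimes G$ is graded by $L\times G$. The part of
$\HH^2(A\rtimes G)_0$ of degree $(\ell,g)$ is the space of $G$-invariants in the
weight $\ell$ part of $\HH^2(A,A_g)_0$; see \cite{S}. By Lemma~\ref{vanish} it
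vanishes unless $(\ell,g)=(0,1)$. So the grading lifts to $\Lambda'$ by
Lemma~\ref{lift}. The part of $G$-degree $1$ is $A(\zeta')$ for a lift $\zeta'$
of $\zeta_R$, by Proposition~\ref{graded}. The part of weight zero is a twisted
group algebra whose cocycle is trivial over $R$. Since $|G|$ is invertible, the
elements of $G$ lift multiplicatively to $\Lambda'$. For the same reason their
action on each block, which lifts a scalar action, is scalar. Hence
$\Lambda'=A(\zeta')\rtimes G$.

(2) The Koszul cochain complex of $\check A$ has terms
$\prod_{n\in\Z}A_i\ot A_i^!$. Its differential is that of \eqref{koszul} for
$g=1$, with the left multiplication composed with the shift $\omega$ of the
index $n$. So it equals $K\ot_{\k[\omega^{\pm1}]}\k^{\Z}$, where $K$ is a
complex of free $\k[\omega^{\pm1}]$-modules of finite rank. The fibers of $K$
compute $\HH^\bullet(A,A_g)_0$ for the scalar automorphisms $g$, over finite
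extensions of $\k$. By Lemmas~\ref{vanish} and \ref{split}, $\HH^2(\check A)$ is
concentrated in weight zero. Thus the $L$-grading lifts to $\Lambda'$.

Choose $t_i\in\Lambda'_{i,i+1}$ of weight $[t]$ lifting $t$. By
Lemma~\ref{sums}, $\Lambda'_{i,i+1}t_{i+1}=t_i\Lambda'_{i+1,i+2}$. Hence the rule
$a\,t_j=t_i\,\theta(a)$ defines $L$-graded isomorphisms
$\theta:\Lambda'_{i,j}\to\Lambda'_{i+1,j+1}$ that respect products. Over $R$,
$\theta$ is the shift composed with $\beta(-,[t])\in T(R)$. Composing $\theta$
with a lift to $T(R')$ of the inverse of this element, we see that the shift
lifts to $\Lambda'$. So $\Lambda'=\check A'$ for an $L$-graded algebra $A'$
lifting $A(\zeta_R)$, and Proposition~\ref{graded} applies.
\end{proof}

\section{Hilbert schemes and Murphy's law}\label{hilbert}

\begin{theorem}\label{main}
Let $\cH$ be the Hilbert scheme over $\Z$ of subschemes of $\PP^{r-1}$ with a
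fixed nonzero Hilbert polynomial, of codimension at least three. For some $N$
there are smooth morphisms of finite type
$$
\cH\longleftarrow\cY\longrightarrow\cM_N,
$$
the first of which is surjective. Each algebra in the image of the second is a
quantum polynomial ring that degenerates to a quantum symmetric algebra. If two
geometric points of $\cY$ give isomorphic graded algebras, then the
corresponding subschemes are projectively equivalent.
\end{theorem}

\subsection{Resolutions of ideals}

Let $W$ have rank $r$, and let $P=S(W)$ be the coordinate ring of $\PP^{r-1}$.
Choose $d$ so that the ideal sheaf $\mathcal I_X$ of every $X\in\cH$ is
$d$-regular, and put
$$
I=\bigoplus_{n\geq d}H^0(\mathcal I_X(n))\subset P .
$$
The components of $I$ and $P/I$ form vector bundles on $\cH$, compatibly with
base change. Over a field, $I$ has a linear free resolution \cite{EG}. Therefore
$$
E=I_d,\qquad U=\ker(W\ot E\to I_{d+1}),\qquad F=\ker(W\ot U\to S^2W\ot E)
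$$
are vector bundles on $\cH$, and \eqref{complex} is the beginning of the
resolution of $I$. Since $\rk E\sim d^{\,r-1}/(r-1)!$ and $\rk U\sim(r-1)\rk E$,
we may enlarge $d$ so that $\rk W<\rk E<\rk U$.

Over a field, $P/I$ has support of codimension at least three, so
\begin{equation}\label{ext}
\Hom_P(I,P)=P,\qquad\Ext^1_P(I,P)=\Ext^2_P(P/I,P)=0 .
\end{equation}
Condition (C1) holds by construction. To check (C2), suppose that $\xi\in U^*$
vanishes on the image of $W^*\ot F$. Then $\xi$ is a cocycle in the dual of the
resolution, and hence a coboundary by \eqref{ext}. The entries of $\psi$ have
positive degree, so $\xi=0$.

Let $\cH'\to\cH$ be the bundle of bases of $E$, $U$, and $F$. We have defined a
morphism $\cH'\to\cC$.

\begin{lemma}\label{smooth}
The morphism $\cH'\to\cC$ is smooth.
\end{lemma}

\begin{proof}
Let $R'\to R$ be a surjection of Artin local rings. Take a point of $\cH'(R)$,
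with ideal $I_R$, and a lift $(\phi',\psi')\in\cC(R')$ of its complex. By
Lemma~\ref{split}, the cokernel $I'$ of $\psi'$ has free components.

The dual of the complex $(\phi',\psi')$ is exact modulo $\m$ by \eqref{ext}.
By Lemma~\ref{split} again, $\Hom(I',P_{R'})$ commutes with base change. So the
inclusion $I_R\to P_R$ lifts to a graded map $I'\to P_{R'}$. This map is
injective modulo $\m$, hence split injective in each degree. It therefore
defines a flat subscheme $X'\in\cH(R')$. Comparing ranks shows that $I'$ is the
truncated ideal of $X'$. The maps from the free modules $E,U,F$ to the
corresponding bundles at $X'$ are isomorphisms, since they are so modulo $\m$.
This gives the required point of $\cH'(R')$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Put $\cY=\GL_N\times(\cZ\times_{\cC}\cH')$. The map $\cY\to\cH$ is smooth and
surjective, with geometrically irreducible fibers. The map $\cY\to\cM_N$ is
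smooth by Lemma~\ref{smooth} and Theorem~\ref{versal}. The algebras in its image
were described in Section~\ref{construction}.

For the last statement, work over an algebraically closed field. An automorphism
of $A(\zeta)$ that commutes with $T$ preserves the blocks, so each $Q_j$ is an
eigenvector for it. As in Steps 4 and 5 of Proposition~\ref{graded}, it is a
scalar on each block, and it then lies in $T$. Thus $T$ is a maximal torus in
the group of graded automorphisms.

Maximal tori are conjugate, so if $A(\zeta)\cong A(\zeta')$, there is an
isomorphism that sends blocks to blocks. It preserves each of $W,E,U$, by their
dimensions. It preserves the line spanned by $z$, which is the only block $Y$
with $YU\neq UY$. By \eqref{relations} it therefore carries $\psi$ to a nonzero
multiple of $\psi'$. So after a linear change of coordinates the truncated
ideals are isomorphic as graded $P$-modules. By \eqref{ext} they are then equal.
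\end{proof}

\subsection{Consequences}

\begin{corollary}\label{murphy}
Every singularity type occurs on some $\cM_N$, at a quantum polynomial ring that
degenerates to a quantum symmetric algebra.
\end{corollary}

\begin{proof}
Every singularity type occurs on the Hilbert scheme of nonsingular surfaces in
$\PP^5$, by \cite[Theorem 1.1]{V}. These have codimension three, so
Theorem~\ref{main} applies.
\end{proof}

The proof shows that every singularity type occurs on a scheme $\cZ$. By
Theorem~\ref{variants}, it therefore also occurs on a versal deformation space
of a noncommutative projective space, and of a skew group algebra $A\rtimes G$.
For $G$ one can take any cyclic group of order invertible in the residue field,
after adjoining roots of unity.

\begin{corollary}\label{pathologies}
\leavevmode
\begin{enumerate}
\item For every prime $p$ and every $n\geq1$, there is a quantum polynomial ring
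over a finite field $\k$ of characteristic $p$ that deforms over the ring of
Witt vectors of length $n$ of $\k$, but over no local ring in which
$p^n\neq0$.
\item For some $N$, the scheme $\cM_N\ot\CC$ has an irreducible component that
is nowhere reduced and whose general point is a quantum polynomial ring.
\item For every $g\geq2$ there is an irreducible component of some
$\cM_N\ot\CC$, whose general point is a quantum polynomial ring, with a dominant
rational map to the moduli space $M_g$ of curves. In particular, not all such
components are unirational.
\end{enumerate}
\end{corollary}

\begin{proof}
Let $\mathcal O\subset\cM_N$ be the image of $\cY$. It is open, and its points
are quantum polynomial rings.

(1) Smoothness over $\Z/p^n$ at a point ascends and descends along smooth
morphisms. Applying Corollary~\ref{murphy} to $\Spec\Z/p^n$, we find a nonempty
open subset of $\mathcal O$ that is smooth over $\Z/p^n$. Take a closed point of
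it. This point lifts to the Witt vectors of length $n$ by smoothness. By
Lemma~\ref{flat}, a deformation over a local ring $R$ gives an $R$-point of the
same open subset, so $p^n=0$ in $R$.

(2) Apply Corollary~\ref{murphy} to the generic point of
$\Spec\Z[\epsilon]/(\epsilon^2)$. Smooth morphisms are open, and reducedness
ascends and descends along them. So $\mathcal O\ot\CC$ has a nonempty open
subset that is nowhere reduced.

(3) Curves of genus $g$ and large degree in $\PP^4$ form a smooth irreducible
open subset of a Hilbert scheme $\cH\ot\CC$, and this subset dominates $M_g$.
Its preimage $\cY_0$ in $\cY\ot\CC$ is smooth and irreducible. The image
$\mathcal O_0$ of $\cY_0$ is open in $\cM_N\ot\CC$, so its closure is a
component. By Theorem~\ref{main}, the two maps
$\cY_0\times_{\mathcal O_0}\cY_0\to M_g$ agree on closed points. Their source is
reduced, so they are equal, and $\cY_0\to M_g$ descends to $\mathcal O_0$.
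Finally, $M_{25}$ is of general type \cite{HM}.
\end{proof}

Let $\mathcal P_N$ be the scheme over $\Q$ of Poisson brackets on
$\Q[x_1,\ldots,x_N]$ for which each $\{x_i,x_j\}$ is a quadratic form.

\begin{corollary}\label{poisson}
Every singularity type with residue field of characteristic zero occurs on some
$\mathcal P_N$.
\end{corollary}

\begin{proof}
Kontsevich \cite[Section 2.3]{K} proved that the completion of $\mathcal P_N$ at
zero is isomorphic to the completion of $\cM_N\ot\Q$ at the commutative algebra.
By Artin approximation \cite[Corollary 2.6]{A}, these two points have a common
\'etale neighborhood.

Choose a point of a Hilbert scheme $\cH$ with the given singularity type, and
let $\eta\in\cM_N$ be the image of the generic point of its fiber in $\cY$. Then
$\eta$ has the same singularity type. Its closure is stable under $\GL_N$, so it
contains the algebras $S_{\bf q}(V)$ of \eqref{q} for all generic $\kappa$ and
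all $p_j\neq0,1$. Letting $\kappa$ and the $p_j$ tend to $1$, we see that the
closure contains the commutative algebra. Hence $\eta$ lies in the image of the
\'etale neighborhood, and its singularity type occurs on $\mathcal P_N$.
\end{proof}

\begin{thebibliography}{NSW}

\bibitem[A]{A} M.\ Artin,
\textit{Algebraic approximation of structures over complete local rings},
Publ.\ Math.\ IH\'ES \textbf{36} (1969), 23--58.

\bibitem[AS]{AS} M.\ Artin and W.\ Schelter,
\textit{Graded algebras of global dimension 3},
Adv.\ Math.\ \textbf{66} (1987), 171--216.

\bibitem[AST]{AST} M.\ Artin, W.\ Schelter, and J.\ Tate,
\textit{Quantum deformations of $\GL_n$},
Comm.\ Pure Appl.\ Math.\ \textbf{44} (1991), 879--895.

\bibitem[ATV]{ATV} M.\ Artin, J.\ Tate, and M.\ Van den Bergh,
\textit{Some algebras associated to automorphisms of elliptic curves},
in: The Grothendieck Festschrift I, Birkh\"auser, 1990, 33--85.

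\bibitem[BI]{BI} V.\ Bhatoy and C.\ Ingalls,
\textit{Discrete invariants of Koszul Artin--Schelter regular algebras of
dimension four}, \texttt{arXiv:2602.13178}.

\bibitem[BP]{BP} A.\ I.\ Bondal and A.\ E.\ Polishchuk,
\textit{Homological properties of associative algebras: the method of helices},
Russian Acad.\ Sci.\ Izv.\ Math.\ \textbf{42} (1994), 219--260.

\bibitem[D]{D} V.\ G.\ Drinfeld,
\textit{On quadratic commutation relations in the quasiclassical case},
Selecta Math.\ Soviet.\ \textbf{11} (1992), 317--326.

\bibitem[EG]{EG} D.\ Eisenbud and S.\ Goto,
\textit{Linear free resolutions and minimal multiplicity},
J.\ Algebra \textbf{88} (1984), 89--133.

\bibitem[HM]{HM} J.\ Harris and D.\ Mumford,
\textit{On the Kodaira dimension of the moduli space of curves},
Invent.\ Math.\ \textbf{67} (1982), 23--88.

\bibitem[Je]{Je} J.\ Jelisiejew,
\textit{Pathologies on the Hilbert scheme of points},
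Invent.\ Math.\ \textbf{220} (2020), 581--610.

\bibitem[Jo]{Jo} D.\ A.\ Jordan,
\textit{Iterated skew polynomial rings and quantum groups},
J.\ Algebra \textbf{156} (1993), 194--218.

\bibitem[K]{K} M.\ Kontsevich,
\textit{Deformation quantization of algebraic varieties},
Lett.\ Math.\ Phys.\ \textbf{56} (2001), 271--294.

\bibitem[LS]{LS} V.\ Levandovskyy and A.\ V.\ Shepler,
\textit{Quantum Drinfeld Hecke algebras},
Canad.\ J.\ Math.\ \textbf{66} (2014), 874--901.

\bibitem[MPS]{MPS} M.\ Matviichuk, B.\ Pym, and T.\ Schedler,
\textit{Creating quantum projective spaces by deforming $q$-symmetric algebras},
\texttt{arXiv:2411.10425}.

\bibitem[NSW]{NSW} D.\ Naidu, P.\ Shroff, and S.\ Witherspoon,
\textit{Hochschild cohomology of group extensions of quantum symmetric algebras},
Proc.\ Amer.\ Math.\ Soc.\ \textbf{139} (2011), 1553--1567.

\bibitem[NW]{NW} D.\ Naidu and S.\ Witherspoon,
\textit{Hochschild cohomology and quantum Drinfeld Hecke algebras},
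Selecta Math.\ \textbf{22} (2016), 1537--1561.

\bibitem[P]{P} B.\ Pym,
\textit{Quantum deformations of projective three-space},
Adv.\ Math.\ \textbf{281} (2015), 1216--1241.

\bibitem[S]{S} D.\ \c{S}tefan,
\textit{Hochschild cohomology on Hopf Galois extensions},
J.\ Pure Appl.\ Algebra \textbf{103} (1995), 221--233.

\bibitem[V]{V} R.\ Vakil,
\textit{Murphy's law in algebraic geometry: badly-behaved deformation spaces},
Invent.\ Math.\ \textbf{164} (2006), 569--590.

\bibitem[VdB1]{VdB1} M.\ Van den Bergh,
\textit{Noncommutative homology of some three-dimensional quantum spaces},
$K$-Theory \textbf{8} (1994), 213--230.

\bibitem[VdB2]{VdB2} M.\ Van den Bergh,
\textit{Noncommutative quadrics},
Int.\ Math.\ Res.\ Not.\ (2011), no.\ 17, 3983--4026.

\end{thebibliography}
\end{document}
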